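\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\mt{\mathfrak{m}}
\newcommand\st{\mathfrak{s}}
\newcommand\kt{\mathfrak{k}}
\newcommand\pt{\mathfrak{p}}
\newcommand\Li{\mathfrak{L}}
\newcommand\bb{\mathsf{b}}
\newcommand\Id{\mathrm{I}}
\newcommand\Ess{\mathscr{E}}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\End}{End}

\title[Quasiconformal maps in step two]{Quasiconformal maps of rigid Carnot groups of step two}
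\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 30L10, 17B70; Secondary: 53C17, 22E25}
\keywords{Tanaka's prolongation, Carnot group, quasiconformal map, regularity}

\begin{document}

\begin{abstract}
We prove that, if the Lie algebra of a Carnot group of step two has a finite dimensional Tanaka prolongation, then all quasiconformal maps between its open subsets are real analytic. This settles in step two the regularity conjecture for rigid Carnot groups and, as a consequence, Xie's conjecture on the bi-Lipschitz character of quasiconformal maps.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
A fundamental graded Lie algebra $\mt$ defines a left invariant distribution on the corresponding Carnot group $G$. When the maximal effective prolongation of $\mt$ is finite dimensional, it describes all smooth infinitesimal automorphisms of this distribution \cite{Tan}, and $G$ is called \emph{rigid}. Rigidity is decided by a rank condition \cite{DR,OW}. Marini, Medori and Nacinovich \cite{MMN} gave this condition an explicit form for arbitrary structure algebras. For an algebra $\mt=V\oplus W$ of step two it reads
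\begin{equation}\label{rank}\tag{$*$}
\dim_{\C}[X,V_{\C}]\geq2\qquad\text{for all }\;0\neq X\in V_{\C}.
\end{equation}

The transformations that arise in metric geometry are not given as smooth. They are quasiconformal for the Carnot--Carath\'eodory distance, and have one horizontal derivative, almost everywhere \cite{Pa}. The contact equations cannot be differentiated for such maps, and one would like to know whether Tanaka's algebra still governs them. The \emph{regularity conjecture}, stated by Kleiner, M\"uller and Xie \cite{KMX1,KMX2} following Ottazzi and Warhurst \cite{OW}, asserts that all quasiconformal maps of a rigid Carnot group are smooth.

Smoothness is known for maps of class $C^2$ \cite{OW} or $C^1$ \cite{Au,Le}. Without extra regularity it is known when the graded automorphisms act conformally on the first layer \cite{Pa,CC}. It passes to products \cite{KMX1}, and there are results for certain complexified groups and for flag manifolds \cite{KMX1,KMX3}. These last results use a description of the automorphism group, which is not available for a general algebra of step two.

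Our main result, Theorem~\ref{main}, proves the conjecture for all groups of step two: \emph{if \eqref{rank} holds, then every quasiconformal map between open subsets of $G$ is real analytic.} Together with \cite{KMX2}, this gives Xie's conjecture in step two: the real Heisenberg groups are the only groups of step two that can carry quasiconformal maps which are not locally bi-Lipschitz. Groups of higher step are not treated.

\smallskip
The paper is organised as follows.

In \S\ref{s1} we fix the setting. The displacement of a map solves the linear equation of contact vector fields up to a quadratic error, and the difficulty is to control this error.

In \S\ref{s2} we show that a map is analytic near a point where all its blow-ups are affine, and that there always are points where it is analytic. The first fact comes from a decay argument by compactness. For the second we look near points of almost maximal distortion; the use of extremal values of a gradient is borrowed from the theory of differential inclusions (see e.g.\ \cite{Ki}).

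In \S\ref{s3} we treat, by induction on the dimension, maps whose differential preserves a subspace of $V$. We use results of \cite{LX,KMX1,KMX2} and, like those papers, the divergence of cosets of a subgroup.

In \S\ref{s4} we show that a counterexample would produce a nontrivial quasiconformal map with compact support. We shrink supports by taking commutators, a classical device for groups of homeomorphisms (see e.g.\ \cite{Ep}).

In \S\ref{s5} we derive from such a map, with the help of the pullback theorem of \cite{KMX1}, algebraic constraints on the group generated by its differentials.

In \S\ref{s6} we show that these constraints cannot be met. An intersection argument in a Grassmannian forces the quadratic relations of $\mt$ to be irreducible, up to invariants. Kac's method of adding a node to a Dynkin diagram \cite{Ka1} then leaves three algebras, related to $E_7$, $E_8$ and $F_4$, which are excluded directly.

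In \S\ref{s7} we put these results together.

\subsubsection*{Notation}
\begin{itemize}
\item $\mt=V\oplus W$ is a real graded Lie algebra with $[V,V]=W\neq\{0\}$ and $W$ central. We set $n=\dim V$ and $Q=n+2\dim W$.
\item $G$ is $V\times W$ with the product $(x,z)(x',z')=(x+x',z+z'+\frac12[x,x'])$, the unit $e$ and the dilations $\delta_r$. Elements of $\mt$ are viewed both as points of $G$ and as left invariant vector fields.
\item $d$ is a Carnot--Carath\'eodory distance, $B(p,r)$ are its balls and $B_r=B(e,r)$. The mean value over $E$ is $\avg_E$.
\item $G_0$ is the group of graded automorphisms. An element $A\in G_0$ is determined by its action on $V$. We write $|A|$ for a Euclidean norm in $\End V$, and $J(A)$ for the absolute value of its determinant on $\mt$. The maps $p\mapsto q\cdot A(p)$ are called \emph{affine}.
\item The components in $V$ and $W$ of a map $f$ into $G$ are $f_1$ and $f_2$.
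\end{itemize}

\section{Contact fields and quasiconformal maps}\label{s1}
\subsection{The linear equation}
A vector field with left invariant components $w=(w_1,w_2)$ preserves the distribution $V$ if and only if $Lw=0$, where
\[
(Lw)(X)=Xw_2-[w_1,X],\qquad X\in V.
\]
The polynomial solutions form Tanaka's prolongation of $\mt$ \cite{Tan}. It is finite dimensional, i.e.\ $G$ is rigid, if and only if \eqref{rank} holds \cite[\S4]{MMN}. In this case $n\geq3$, $\dim W\geq2$, and $V$ has no nonzero central element. We denote by $Dw_1$ the horizontal derivative $X\mapsto Xw_1$.

\begin{lem}\label{linear}
Let $G$ be rigid.
\begin{itemize}
\item[(a)] A distribution solving $Lw=0$ on a connected open set is a polynomial.
\item[(b)] Let $\theta<1$. Assume that $w$ and $Lw$ are locally integrable on $G$, that $\avg_{B_\rho}|w_1|=o(\rho)$ as $\rho\to\infty$, and that $\avg_{B_\rho}|Lw|\leq M\rho^\theta$ for $\rho\geq1$. Then $|\langle Dw_1,\psi\rangle|\leq C_{\psi,\theta}M$ for each test function $\psi$.
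\end{itemize}
\end{lem}
\begin{proof}
Let $\mathcal U$ be the graded algebra of left invariant differential operators. Grade $\mathcal U\otimes(V^*\oplus W^*)$ by giving degree $1$ to $V^*$ and $0$ to $W^*$. Its quotient by the submodule generated by the components of $L$ has as graded dual the space of polynomial solutions (cf.\ \cite[\S2]{MMN}). Hence this quotient vanishes in high degrees. In particular all high order derivatives of a solution are zero, which gives (a).

Moreover, if $P\in\mathcal U$ is homogeneous of large degree $j$, then $Pw_1=P'Lw$, with $P'$ homogeneous of degree $j$. Set $\psi_\rho=\rho^{-Q}\psi\circ\delta_{1/\rho}$. For large $j$ we obtain
\begin{equation}\label{descent}
|\langle Pw_1,\psi_\rho\rangle|\leq CM\rho^{\theta-j},\qquad\rho\geq1,
\end{equation}
with $C$ depending on $P,\psi,\theta$. Let $j\geq1$ and assume \eqref{descent} in degree $j+1$. Having zero integral, $\psi-\psi_2$ is a sum $\sum X_i\psi^i$, with $X_i\in V$ and test functions $\psi^i$. Thus
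\[
\langle Pw_1,\psi_\rho-\psi_{2\rho}\rangle=-\rho\sum\langle X_iPw_1,\psi^i_\rho\rangle=O(M\rho^{\theta-j}).
\]
Since $\langle Pw_1,\psi_\rho\rangle\to0$ as $\rho\to\infty$, a dyadic summation gives \eqref{descent} in degree $j$. The case $j=\rho=1$ is (b).
\end{proof}

\subsection{Quasiconformal maps}
By a \emph{quasiconformal map} we mean a locally quasisymmetric homeomorphism between open subsets of $G$. The usual definitions imply this one, and imply quasisymmetry for homeomorphisms of $G$ onto itself \cite{HK}. We shall use the following standard facts (see \cite{Pa,HK} and \cite[\S2]{KMX1}).

Inverses and compositions of quasiconformal maps are quasiconformal. The image of $B(p,r)$ by an $\eta$-quasisymmetric map $f$ contains a ball about $f(p)$ of radius comparable to $\diam f(B(p,r))$. A sequence of $\eta$-quasisymmetric maps, whose domains exhaust $G$, with $f(e)$ bounded and $\diam f(B_1)$ bounded above and below, subconverges to an $\eta$-quasisymmetric homeomorphism of $G$.

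A quasiconformal map belongs to the horizontal Sobolev space $W^{1,p}_{\rm loc}$ for some $p>Q$, and has almost everywhere a Pansu differential $Df\in G_0$. With $J_f=J(Df)$ we have $\vol f(E)=\int_EJ_f$. The sign of the determinant of $Df$ on $\mt$ is locally constant. If $f$ is $\eta$-quasisymmetric, then $|Df|^Q\leq K(\eta)J_f$, so that $Df/|Df|$ stays in a compact subset of $G_0$. If $Df$ preserves a subspace $V'$ of $V$, then $f$ maps each segment $t\mapsto p\cdot tY$, $Y\in V'$, into a left coset of $V'+[V',V']$. For the Poincar\'e inequality and Rellich's theorem we refer to \cite{HaK}.

The \emph{displacement} of $f$ is $w(p)=p^{-1}f(p)$. The relations $Xf_1=Df\,X$ and $Xf_2=\frac12[f_1,Xf_1]$ give
\begin{equation}\label{E}
Dw_1=Df-\Id,\qquad Xw_2-[w_1,X]=\tfrac12[w_1,Xw_1],\quad X\in V.
\end{equation}

The idea of transporting right invariant vector fields by $f$ is taken from \cite{OW,Le}.

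\begin{lem}\label{flow}
Let $G$ be rigid, $f$ locally bi-Lipschitz on a connected open set, and $(Y,T)\in\mt$. Let $w^t$ be the displacement of $f\circ\ell_t\circ f^{-1}$, where $\ell_t$ is the left translation by $(tY,tT)$. Assume that $|w^t_1|\,|Dw^t_1|=o(t)$ in $L^1_{\rm loc}$ as $t\to0^+$. Then $w^t/t$ converges, as a distribution, to a polynomial $v$, and
\[
v_2(f(p))=Df(p)\,(T+[Y,x])\qquad\text{for almost all }p=(x,z).
\]
\end{lem}
\begin{proof}
We have $\ell_t(p)=p\cdot(tY,tT+t[Y,x])$. Thus $w_2^t/t$ is locally bounded and, by Pansu differentiability, converges almost everywhere to $v_2$. By \eqref{E}, $L(w^t/t)\to0$. Hence $[w_1^t/t,X]$ converges for all $X\in V$, and so does $w^t_1/t$. The limit is a polynomial by Lemma~\ref{linear}.
\end{proof}

\section{Regular points}\label{s2}
From now on, until \S\ref{s7}, the group $G$ is rigid.

\begin{defn}
A point $p$ is \emph{regular} for a quasiconformal map $f$ if $f$ is an analytic diffeomorphism near $p$. A \emph{blow-up} of $f$ at $p$ is a homeomorphism of $G$ that is a limit of maps $y\mapsto f(q_k\delta_{s_k}y)$, normalised by left translations and dilations, where $q_k\to p$ and $s_k\to0$.
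\end{defn}

\subsection{Flatness}
Let $f$ be $\eta$-quasisymmetric on an open set $\Omega$. On the space $G\times(0,\infty)$ of balls we use the distance (see \cite{BS})
\[
\varrho\big((p,r),(q,s)\big)=2\log\frac{d(p,q)+\max(r,s)}{\sqrt{rs}}.
\]
For $\bb=(p,r)$ with $B(p,r)\subset\Omega$ we set
\[
\beta(\bb)=\min\Big\{1,\ \inf_{A\in G_0,\,c\in V}\ \frac1r\sup_{B(p,r)}|A^{-1}f_1-c-x|\Big\},
\]
and we put $\beta(\bb)=1$ for the other balls. This number does not change if $f$ is followed by an affine map. Fix $\gamma=2/3$ and define
\[
S(\bb)=\sup_{\bb'}e^{-\gamma\varrho(\bb,\bb')}\beta(\bb').
\]
Then $\beta\leq S$ and $S(\bb')\leq e^{\gamma\varrho(\bb,\bb')}S(\bb)$. When $\beta(\bb)$ is small, we choose $A_{\bb}\in G_0$ giving an error at most $2\beta(\bb)$. By comparing two nearby balls with a third one that contains both, we get
\begin{equation}\label{compare}
|A_{\bb}^{-1}A_{\bb'}-\Id|\leq CS(\bb)
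\end{equation}
when $\varrho(\bb,\bb')$ is bounded by a given constant and $S(\bb)$ is small enough.

\begin{lem}\label{onestep}
There is $\delta=\delta(\eta)>0$ such that $S(\bb)\leq\delta$ implies $\beta(\bb)\leq\frac12S(\bb)$.
\end{lem}
\begin{proof}
Otherwise there is a sequence of maps for which, with $\bb=(e,1)$, we have $\epsilon=S(\bb)\to0$ and $\beta(\bb)>\epsilon/2$. Their domains exhaust $G$. Normalise by $f(e)=e$ and $\diam f(B_1)=1$. Since $f_1(B_1)$ is bounded and contains a ball of fixed radius, $A_{\bb}$ and its inverse are bounded. Hence we can assume that $A_{\bb}=\Id$, keeping the maps uniformly quasisymmetric.

Fix $R\geq1\geq r$. By applying \eqref{compare} along chains of balls we obtain, for small $\epsilon$ and $p\in B_R$, that $|A_{(e,R)}-\Id|\leq C\epsilon R^\gamma$ and $|A_{(p,r)}-\Id|\leq C_R\,\epsilon r^{-\gamma}$. Therefore the displacements satisfy
\[
\sup_{B_R}|w_1|\leq C\epsilon R^{1+\gamma},\qquad\osc_{B(p,r)}w_1\leq C_R\,\epsilon r^{1-\gamma}.
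\]
Thus $w_1/\epsilon$ subconverges locally uniformly to a function $v_1$ that is $O(R^{1+\gamma})$ on $B_R$. The derivatives $Dw_1$ are bounded in $L^Q_{\rm loc}$, because $|Df|^Q\leq KJ_f$, and so they tend weakly to $0$. Then $[w_1/\epsilon,Xw_1]$ also tends weakly to $0$. By \eqref{E} and the Poincar\'e inequality, $w_2/\epsilon$ subconverges weakly, modulo constants, to some $v_2$, and $Lv=0$.

By Lemma~\ref{linear} and the growth bound, $v_1=c+Yx$, with $c\in V$ and $Y\in\End V$. The homogeneous part of degree zero of a contact field is a derivation, so that $Y$ belongs to the Lie algebra of $G_0$. Now $\exp(-\epsilon Y)f_1-\epsilon c-x=o(\epsilon)$ on $B_1$, contradicting $\beta(\bb)>\epsilon/2$.
\end{proof}

We call $\bb$ \emph{bad} if $S(\bb)>\delta$, and denote by $\Delta(\bb)$ the distance from $\bb$ to the set of bad balls. If $\bb'$ is not bad, then $e^{-\gamma\varrho(\bb,\bb')}\beta(\bb')\leq\frac12S(\bb)$. Hence only bad balls matter in the definition of $S(\bb)$, and
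\begin{equation}\label{decay}
S(\bb)\leq e^{-\gamma\Delta(\bb)}.
\end{equation}
Within a bounded distance of a bad ball there is a ball with $\beta>\delta$. Thus a limit of normalised maps for which $(e,1)$ is bad is never affine.

\begin{prop}\label{epsreg}
If $p_0$ is not regular, there are bad balls $(q,s)$ with $q\to p_0$ and $s\to0$. In particular, $f$ has a blow-up at $p_0$ which is not affine.
\end{prop}
\begin{proof}
If there are no such balls, \eqref{decay} gives $S(p,r)\leq Cr^\gamma$ for $p$ near $p_0$. By \eqref{compare}, as $r\to0$ the $A_{(p,r)}$ converge to a $\gamma$-H\"older function $A(p)\in G_0$, and
\[
f_1(p')-f_1(p)=A(p)(x'-x)+O\big(d(p,p')^{1+\gamma}\big).
\]
Thus $Df=A$, and $f$ is bi-Lipschitz near $p_0$. In Lemma~\ref{flow} we have $d(p,\ell_tp)=O(\sqrt t)$, so that $w_1^t=O(t^{(1+\gamma)/2})$ and $Dw_1^t=O(t^{\gamma/2})$. The lemma applies because $\gamma>1/2$. It shows that $(AT)\circ f^{-1}$ and $(A[Y,x])\circ f^{-1}$ are polynomials for all $T$ and $Y$. Hence $x\circ f^{-1}$ is analytic. By the contact equation $z\circ f^{-1}$ has analytic horizontal derivatives, and is analytic too. The differential of $f^{-1}$ is block triangular with invertible diagonal blocks. Therefore $p_0$ is regular.
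\end{proof}

\subsection{Existence of regular points}
Let $\|\cdot\|$ be a Euclidean norm on $\End V$ with $\|\Id\|=1$. If $\|Dg\|^Q\leq J_g$, then, as $J^{2/Q}\leq1+\frac2Q(J-1)$, the displacement of $g$ satisfies
\begin{equation}\label{convex}
\|Dw_1\|^2\leq\tfrac2Q(J_g-1)-2\langle\Id,Dw_1\rangle.
\end{equation}

\begin{lem}\label{liouville}
Let $g$ be a quasisymmetric homeomorphism of $G$, with $\|Dg\|^Q\leq J_g$ and $\osc_{B_R}(g_1-x)=O(R^{1-\gamma})$ as $R\to\infty$. Then $g$ is a left translation.
\end{lem}
\begin{proof}
Let $g^R$ be $\delta_{1/R}\circ g\circ\delta_R$, followed by the left translation for which its displacement $w$ has mean zero on $B_1$. Norms without indication of the domain refer to $B_3$. We have $\|w_1\|_{L^\infty}\leq CR^{-\gamma}$. Hence the $g^R$ are locally equicontinuous and $\|Dw_1\|_{L^2}$ is bounded. By \eqref{E} and the Poincar\'e inequality,
\begin{equation}\label{wtwo}
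\|w\|_{L^2}\leq C\|w_1\|_{L^2}+CR^{-\gamma}\|Dw_1\|_{L^2}.
\end{equation}
In particular $g^R$ tends to the identity on $B_3$ as $R\to\infty$.

Take $0\leq\varphi\in C_c^\infty(B_2)$, equal to $1$ on $B_{3/2}$. Multiply \eqref{convex} for $g^R$ by $\varphi\circ g^R$ and integrate. We have $\int(\varphi\circ g^R)J_{g^R}=\int\varphi$ and $\varphi\circ g^R=\varphi+w\varphi+O(|w|^2)$, where $w\varphi$ is the derivative of $\varphi$ along the vector field $w$. For large $R$ this gives
\begin{equation}\label{cacc}
\int_{B_1}\|Dw_1\|^2\leq\Lambda(w)+C\|w\|_{L^2}\big(\|w\|_{L^2}+\|Dw_1\|_{L^2}\big),
\end{equation}
where $\Lambda(w)=-\frac2Q\int w\varphi-2\int\varphi\langle\Id,Dw_1\rangle$. Note that $|\Lambda(w)|\leq C\|w\|_{L^2}$. Also, by integration by parts and the identity
\[
[X,Y]w_2=[Xw_1,Y]-[Yw_1,X]+X(Lw)(Y)-Y(Lw)(X),
\]
$\Lambda(w)$ is a sum of pairings of $Dw_1$ and $Lw$ with fixed test functions.

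Set $E(R)=\avg_{B_R}\|Dg-\Id\|^2$. By \eqref{wtwo} and \eqref{cacc}, $E(R)=O(R^{-\gamma})$. Assume that $E$ is not identically zero. By maximising $R^{\gamma/2}E(R)$ on half lines we find a sequence $R\to\infty$ such that $\epsilon^2=E(R)>0$ and $E(\rho R)\leq\epsilon^2\rho^{-\gamma/2}$ for $\rho\geq1$. The Poincar\'e inequality on dyadic balls and \eqref{E} yield
\begin{equation}\label{growth}
\avg_{B_\rho}|w_1|^2\leq C\epsilon^2\rho^{2-\gamma/2},\qquad\avg_{B_\rho}|Lw|\leq C\epsilon^2\rho^{1-\gamma/2},\qquad\rho\geq1.
\end{equation}
By Lemma~\ref{linear}(b), $Dw_1/\epsilon\to0$ as a distribution. Then $w_1/\epsilon\to0$ in $L^2_{\rm loc}$, by Rellich's theorem. Hence $\|w\|_{L^2}=o(\epsilon)$ by \eqref{wtwo}, and $Lw/\epsilon^2\to0$ in $L^1_{\rm loc}$ by \eqref{E}. In view of \eqref{growth} we can apply Lemma~\ref{linear}(b) again, with $\theta=1-\gamma/4$ and $M=o(\epsilon^2)$, to get $\Lambda(w)=o(\epsilon^2)$. Now \eqref{cacc} reads $\epsilon^2=o(\epsilon^2)$, a contradiction.
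\end{proof}

\begin{prop}\label{exist}
Every quasiconformal map has regular points.
\end{prop}
\begin{proof}
Assume that $f$ is $\eta$-quasisymmetric and has no regular point. Let $K$ be the essential supremum of $|Df|^Q/J_f$. Choose points of differentiability $p_m$ where this ratio tends to $K$, and such that $Df(p_m)/|Df(p_m)|$ converges to some $A_0\in G_0$. Fix a large $m$ and replace $f$ by $Df(p_m)^{-1}\circ f$. This does not change the bad balls. We look for a bad ball which can be reached from $p_m$ with little change of $A_{\bb}$.

By differentiability, $S(p_m,r)\to0$ and $A_{(p_m,r)}\to\Id$ as $r\to0$. Choose $r_0$ with $\Delta(p_m,r_0)\geq3m$ and $|A_{(p_m,r_0)}-\Id|\leq1/m$. By Proposition~\ref{epsreg} there is a bad ball $(q',s')$ with $d(q',p_m),s'\leq r_0$. Put $\bb_t=(q',e^{-t}r_0)$. Then $\Delta(\bb_0)\geq2m$, and there is a first $\tau>0$ with
\[
\Delta(\bb_\tau)=m+\tau/2.
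\]
Since $\Delta$ is $1$-Lipschitz, $\tau\geq2m/3$. Let $r=e^{-\tau}r_0$, and let $(q,s)$ be a bad ball at distance at most $m+\tau/2+1$ from $\bb_\tau$. Define $h$ by $e^hr=d(q,q')+\max(r,s)$. For $0\leq i\leq\min(h,\tau)$ we have
\[
m+\tfrac12(\tau-i)\leq\varrho\big(\bb_{\tau-i},(q,s)\big)\leq m+\tfrac12\tau+1+2\log2-i,
\]
so that $i<5$. Hence $h\leq5$ and $\log(r/s)=m+\tau/2+O(1)$. By the triangle inequality,
\[
\Delta(q,Rs)\geq\log R-C\qquad\text{for }1\leq R\leq r/s.
\]
We now sum \eqref{compare} and \eqref{decay} along the balls $\bb_t$, $0\leq t\leq\tau$, and then along the balls centred at $q$. With constants $C$ and $R_0$ independent of $m$, we obtain
\[
\beta(q,Rs)\leq CR^{-\gamma},\qquad|A_{(q,Rs)}-\Id|\leq CR^{-\gamma}+C/m,\qquad R_0\leq R\leq r/s.
\]

As $m\to\infty$, the maps $y\mapsto\delta_{1/s}\big(f(q)^{-1}f(q\delta_sy)\big)$ therefore subconverge to a quasisymmetric homeomorphism $g$, with $\osc_{B_R}(g_1-x)=O(R^{1-\gamma})$. It is not affine, because the balls $(q,s)$ are bad. Set $\|A\|=|A_0A|$. The choice of $p_m$, the weak lower semicontinuity of $\int\|Dg\|^Q$ and the convergence of the volumes of images of balls give $\|Dg\|^Q\leq J_g$. This contradicts Lemma~\ref{liouville}.
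\end{proof}

\section{Reducible maps}\label{s3}
In \S\S\ref{s3}--\ref{s6} we assume the inductive hypothesis
\begin{equation}\label{ind}\tag{I}
\parbox{.8\textwidth}{\itshape the quasisymmetric homeomorphisms of every rigid group of step two and dimension less than $\dim G$ are affine.}
\end{equation}
We need three known results on a Carnot group $P$.
\begin{itemize}
\item[(K1)] A quasisymmetric homeomorphism of $P$ that permutes the left cosets of a proper nontrivial horizontally generated subgroup is bi-Lipschitz (\cite{LX}; see also \cite[\S3]{KMX2}).
\item[(K2)] The quasisymmetric homeomorphisms of a complex Heisenberg group are affine \cite[\S1]{KMX1}.
\item[(K3)] Let $P$ be nonrigid, and neither abelian nor a real or complex Heisenberg group. There are a proper nontrivial horizontally generated subgroup $P_1$ and a finite set of graded automorphisms such that each quasisymmetric homeomorphism of $P$, followed by one of them, preserves the foliation by cosets of $P_1$ (\cite[Theorem 1.2]{KMX2}, applied to larger and larger balls).
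\end{itemize}

\begin{lem}\label{normal}
Let $\phi$ be a Lipschitz map from $G$ to a metric space, and $V'$ a subspace of $V$. If $\phi$ is invariant under right translations by $V'$, it is invariant under $[V',V]$.
\end{lem}
\begin{proof}
For $Y\in V'$ and $X\in V$, the element $[Y,X]$ is the group commutator of $tY$ and $X/t$. Hence the distance from $\phi(p\cdot[Y,X])$ to $\phi(p)$ is $O(1/t)$ as $t\to\infty$.
\end{proof}

We denote by $\Ess(f)\subset G_0$ the essential range of $Df$.

\begin{prop}\label{reducible}
Let $f$ be a quasisymmetric homeomorphism of $G$. Assume that $\Ess(f)$ preserves a proper nonzero subspace of $V$, or that $f_1$ is invariant under a line of $W$. Then $f$ is affine.
\end{prop}
\begin{proof}
For $T\in W$ let $g^T$ be the map $p\mapsto f(f^{-1}(p)T)$, and $w^T$ its displacement. Set
\[
Z=\{T\in W\mid w_1^{tT}=0\text{ for all }t\in\R\},\qquad V''=\{Y\in V\mid[Y,V]\subseteq Z\}.
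\]
For $T\in Z$ the function $w^T_2$ is constant by \eqref{E}, so that $f(pT)=f(p)c(T)$, with $c$ linear. If $Z\neq\{0\}$, this and quasisymmetry show that $f$ is bi-Lipschitz. Under the other assumption $f$ is bi-Lipschitz by (K1). Thus $|w_1^T|\leq C|T|^{1/2}$, $|w_2^T|\leq C|T|$, and $w^T$ is Lipschitz by \eqref{E}.

After composing with an automorphism we can assume that $\Id\in\Ess(f)$. Let $H$ be the closed group generated by $\Ess(f)$. It contains the values of $Dg^T$. It acts trivially on $Z$, and $c(T)=T$.

\emph{Step 1.} Let $Y\in V''$. In Lemma~\ref{flow}, applied to $(Y,0)$, we have $w_1^t(f(p))=f_1(p\cdot tY)-f_1(p)=O(t)$, while $Dw_1^t\to0$ in $L^1_{\rm loc}$. Hence $(Df\,Y)\circ f^{-1}$ is a bounded polynomial, i.e.\ a constant. So $H$ acts trivially on $V''$, and it suffices to prove that $V''=V$.

For $Y\in V''$ we now have $Yw_1^T=0$ and $Yw_2^T=[w_1^T,Y]$. Since $w_2^T$ is bounded,
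\begin{equation}\label{comm}
[w_1^T,V'']=0.
\end{equation}
If $w_1^T$ takes values in $V''$, then $Lw^T=0$ by \eqref{E} and \eqref{comm}. Then $w^T$ is a bounded polynomial, so that $w_1^T$ is central and hence zero. Writing $\bar w_1$ for $w_1$ modulo $V''$, we have shown that
\begin{equation}\label{crit}
\bar w_1^{tT}=0\ \text{ for all }t\quad\Longrightarrow\quad T\in Z.
\end{equation}

\emph{Step 2.} Assume that $V''\neq V$, and let $V'$ be minimal among the $H$-invariant subspaces strictly containing $V''$. Set
\[
W'=[V',V']+Z,\qquad W^+=[V',V]+Z\neq Z,\qquad N=V'+W^+.
\]
The subgroup $N$ is normal. Lemma~\ref{normal}, applied to $f$ followed by the projection onto $G/N$, shows that $w^T$ takes values in $N$ when $T\in W^+$. We claim that, for $T\in W^+$,
\begin{equation}\label{star}
\bar w_1^{tT}\text{ is right }V'\text{-invariant for all }t\quad\Longrightarrow\quad T\in Z.
\end{equation}
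Indeed $\bar w_1^{tT}$ is then right $N$-invariant, by Lemma~\ref{normal} and because $g^{tT}$ commutes with $Z$. As $g^{tT}$ is a flow which preserves each coset of $N$, the function $t\mapsto\bar w_1^{tT}(p)$ is additive. Being $O(|t|^{1/2})$, it vanishes, and \eqref{crit} applies.

Suppose that $W'=Z$, and let $T\in W^+$. By \eqref{E}, $Xw^T_2\equiv[w^T_1,X]$ modulo $Z$. Thus $w_2^T$ modulo $Z$ is invariant under $V'$, and hence under $N$. The same holds for its derivatives, because $N$ is normal, and therefore for $\bar w_1^T$. By \eqref{star} we get $W^+=Z$, a contradiction.

Hence there is $T\in W'\setminus Z$, which we fix from now on. The map $f$ permutes the cosets of $V'+W'$, so that $w^{tT}$ takes values in this subgroup. Then \eqref{E} gives $[w_1^{tT},V]\subseteq W'$. By \eqref{crit} and the minimality of $V'$, we conclude that $[V',V]\subseteq W'$.

\emph{Step 3.} The quotient $P=(V'+W')/(V''+Z)$ is a Carnot group of step two. The assumption of the proposition gives $\dim P<\dim G$. For each $p\in G$, the map $y\mapsto f(p)^{-1}f(py)$ induces a bi-Lipschitz homeomorphism $\phi_p$ of $P$. By \eqref{crit},
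\begin{equation}\label{notvert}
\text{some }(\phi_p)_1\text{ is not invariant under }W'/Z.
\end{equation}
So, by \eqref{ind} and (K2), $P$ is neither rigid nor a complex Heisenberg group.

Suppose that (K3) applies. Each $\phi_p$ maps the cosets of $P_1$ to the cosets of exactly one subgroup from a finite list. This subgroup does not depend on $p$, since $\phi_p$ is continuous in $p$ and $G$ is connected. As $\Id\in\Ess(f)$, it is $P_1$, whose first layer is then $H$-invariant. This contradicts the minimality of $V'$. Therefore $P$ is a real Heisenberg group, of dimension $2m+1$, say.

\emph{Step 4.} Consider the $H$-invariant subspaces
\begin{gather*}
V^\perp=\{Y\in V\mid[Y,V']\subseteq Z\},\\
U'=\{X\in V'\mid[X,V'']=0\},\qquad U=\{X\in V'\mid[X,V^\perp]=0\}.
\end{gather*}
We have $V'+V^\perp=V$ and $V'\cap V^\perp=V''$. By \eqref{comm}, \eqref{crit} and minimality, $U'+V''=V'$. Let $A$ be a value of $Dg^{tT}$, $X\in U'$ and $Y\in V^\perp$. Then $AY-Y\in V'\cap V^\perp$ and $[X,Y]\in Z$, so that
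\[
[X,Y]=[AX,AY]=[AX,Y].
\]
Thus $(A-\Id)U'\subseteq U$. By \eqref{star}, $U$ is not contained in $V''$, and so $U+V''=V'$. The elements of $U\cap V''$ commute with $U+V^\perp=V$, hence are zero. Therefore $U\simeq V'/V''$ is irreducible, and $[U,V]=[U,U]$. Rigidity gives $\dim[U,U]\geq2$.

Let $\omega$ be the symplectic form on $U$ defined by the bracket modulo $Z$, and $\omega'$ a component of the bracket which is not proportional to $\omega$. We can arrange that $\omega^{-1}\omega'$ has trace zero. For $A\in H$ we have $A^*\omega=\lambda\omega$ and $A^*\omega'=\omega'+c\,\omega$, because $H$ acts trivially on $Z$. Taking traces gives $c=0$. By irreducibility $\omega'$ is nondegenerate, and hence $\lambda^m=\det(A|_U)=1$. So $\lambda=\pm1$, and $\lambda$ is also the determinant of $A$ on $P$.

It follows that, for almost all $p$, the map $\phi=\phi_p$ preserves volume and has constant $\lambda$. For $X$ in the first layer of $P$, the field $(D\phi)^{-1}X$ is then divergence free, by a change of variables. Let $h=\omega(X,\phi_1)$, and let $X_i,Y_i$ be a symplectic basis. This field equals $\pm\sum\big((Y_ih)X_i-(X_ih)Y_i\big)$, and its divergence is $\pm m[X_1,Y_1]h$. Thus $\phi_1$ is invariant under the centre of $P$. By continuity this holds for all $p$, contradicting \eqref{notvert}.
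\end{proof}

\begin{cor}\label{localred}
If the differential of a quasiconformal map preserves a proper nonzero subspace $V_0$ of $V$ near $p$, then $p$ is regular.
\end{cor}
\begin{proof}
The condition $f_1(qY)-f_1(q)\in V_0$, for $Y\in V_0$, passes to blow-ups. Apply Propositions~\ref{reducible} and~\ref{epsreg}.
\end{proof}

\section{Reduction to maps with compact support}\label{s4}
In this section we assume that some quasiconformal map has a point which is not regular. By Corollary~\ref{localred}, $G_0$ is then irreducible on $V$. We denote by $\Fix^\circ k$ the interior of the set of fixed points of $k$. The points of its boundary $\partial\Fix^\circ k$, taken in the domain of $k$, are not regular.

\begin{lem}\label{separate}
For each $h\neq e$ and each $R>d(e,h)$ there is a quasiconformal map $k$ on $B_R$, with $e\in\partial\Fix^\circ k$ and $h\in\Fix^\circ k$.
\end{lem}
\begin{proof}
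Let $f$ have a connected domain and a point $p_1$ which is not regular. Near a regular point $p_0$, given by Proposition~\ref{exist}, $f$ takes the right invariant field of $y\in\mt$ to a contact field. This extends to a polynomial contact field $v_y$ on $G$, linear in $y$. For small $y$ the maps
\[
p\longmapsto\exp(-v_y)\big(f(y\cdot f^{-1}(p))\big)
\]
are quasiconformal on a fixed connected open set containing $f(p_0)$ and $f(p_1)$, and are the identity near $f(p_0)$. They cannot all be the identity: otherwise $f(yp_1)=\exp(v_y)f(p_1)$, and the injective map $f$ would be regular at $p_1$. So there is $k$, with a connected domain, for which $\partial\Fix^\circ k\neq\emptyset$.

By Bony's theorem \cite{Bo}, a closed set is invariant under every smooth vector field which is tangent to all its exterior Euclidean spheres at their points of contact. The complement of $\Fix^\circ k$ is not invariant under all horizontal fields, by Chow's theorem. Hence there are $q\in\partial\Fix^\circ k$ and $0\neq\xi\in V^*$ such that $q\delta_t(x,z)\in\Fix^\circ k$ whenever $\xi(x)>0$ and $t$ is small.

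Let $h=(x,z)$ with $x\neq0$. As $G_0$ is irreducible and contains $-\Id_V$, there is $A\in G_0$ with $\xi(Ax)>0$. It suffices to conjugate $k$ by $p\mapsto q\delta_t(Ap)$, with $t$ small.

Finally let $h\in W$. By Proposition~\ref{epsreg} there is a quasisymmetric homeomorphism $g$ of $G$ which is not affine. By Proposition~\ref{reducible} there are $p$ and $t>0$ with $g_1(p\cdot th)\neq g_1(p)$. Using translations and a dilation we can assume that $g(e)=e$ and $g(h)\notin W$. We apply the previous case to $g(h)$, with a large radius, and take $g^{-1}kg$.
\end{proof}

\begin{lem}\label{noncomm}
Let $c$ and $k$ be quasiconformal, and $q\in\partial\Fix^\circ c\cap\partial\Fix^\circ k$. For every neighbourhood $O$ of $q$ there are arbitrarily small left translations $\sigma,\tau$ such that $\sigma c\sigma^{-1}$ and $k_\tau=k^{-1}\tau k\tau^{-1}$ do not commute on $O$.
\end{lem}
\begin{proof}
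Assume that they commute for all small $\sigma,\tau$. Let $F$ be the set of fixed points of $c$. For $p$ near $q$ we have $p\in\sigma F$ if and only if $k_\tau(p)\in\sigma F$. Put $u=p^{-1}k_\tau(p)$. By letting $\sigma$ vary we find a ball $O'$ about $q$ such that, for all $p$ close to $q$ and all small $\tau$,
\begin{equation}\label{stab}
y\in F\iff yu\in F,\qquad y\in O'.
\end{equation}
The left invariant fields whose local flows on $O'$ preserve $F$ form a subalgebra $\pt$. It is proper, because $\emptyset\neq F\cap O'\neq O'$. Hence its projection to $V$ lies in a hyperplane $U$.

All small $u$ satisfying \eqref{stab} belong to $\pt$. Otherwise, after multiplication by small elements of $\pt$, we would get nonzero $u_j\to0$, in a linear complement of $\pt$, which satisfy \eqref{stab} on compact sets exhausting $O'$. By taking powers we see that a limit of $u_j/|u_j|$ would belong to $\pt$.

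Thus the horizontal displacement of $k_\tau$ lies in $U$ near $q$. Since $k_\tau(\tau q)=k^{-1}(\tau q)$, the same is true for $k^{-1}$. Then $Dk^{-1}$ preserves $U$, and $q$ is regular by Corollary~\ref{localred}. This is a contradiction.
\end{proof}

\begin{prop}\label{compact}
There is a quasiconformal homeomorphism of $G$, different from the identity, which is the identity outside a compact set.
\end{prop}
\begin{proof}
Let $\Omega$ be a Euclidean ball about $e$. By Lemma~\ref{separate} we can cover $\partial\Omega$ by compact sets $K_1,\dots,K_m$, and find $k_1,\dots,k_m$, defined near $\overline\Omega$, with $e\in\partial\Fix^\circ k_j$ and $K_j\subset\Fix^\circ k_j$.

We claim that, for each $j$ and $\epsilon>0$, there is a quasiconformal map $c$, defined near $\overline\Omega$, which moves points by less than $\epsilon$ and satisfies
\[
K_1\cup\dots\cup K_j\subset\Fix^\circ c,\qquad\partial\Fix^\circ c\cap B_\epsilon\neq\emptyset.
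\]
For $j=1$ take $c=(k_1)_\tau$, where $\tau$ is small and $\tau e$ is not fixed by $k_1$.

For the inductive step, start from a map $c$ for $j$ and a much smaller $\epsilon$, with $q\in\partial\Fix^\circ c$ close to $e$. Let $k$ be the conjugate of $k_{j+1}$ by the left translation by $q$. Then $\Fix^\circ k$ contains $K_{j+1}$ and $c(K_{j+1})$. Take a small ball $O$ about $q$, and $\sigma,\tau$ as in Lemma~\ref{noncomm}. Put $c'=\sigma c\sigma^{-1}$ and $\tilde c=c'^{-1}k_\tau^{-1}c'k_\tau$. If $\sigma$ and $\tau$ are small enough, $\tilde c$ is as close to the identity as we wish. It is the identity near $K_1\cup\dots\cup K_{j+1}$ and on an open subset of $O\cap\Fix^\circ c$, but not on the whole of $O$. This proves the claim.

For $j=m$ the map $c$ preserves $\Omega$. We extend $c|_\Omega$ by the identity.
\end{proof}

\section{Constraints on the structure group}\label{s5}
In this section and the next, $f$ is a map as in Proposition~\ref{compact}, $w$ is its displacement, and $H\subseteq G_0$ is the Zariski closure of the group generated by $\Ess(f)$. By Corollary~\ref{localred}, $H$ is irreducible on $V$. In particular it is reductive.

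\subsection{Solutions with compact support}
Let $R\subset\Lambda^2V$ be the kernel of the bracket. We identify $W^*$ with its annihilator in $\Lambda^2V^*$.

\begin{defn}
A subspace $R'$ of $\Lambda^2V_{\C}$, or of $\Lambda^2V$, has \emph{full rank} if there is $0\neq\xi\in V^*_{\C}$ such that $\xi\wedge\eta$ annihilates $R'$ only for $\eta\in\C\xi$.
\end{defn}
This says that the contractions $i_\xi r$, $r\in R'$, span a space of dimension $n-1$. The same then holds for generic real $\xi$.

For a horizontal one-form $a$, i.e.\ a distribution on $G$ with values in $V^*_{\C}$, and $r=\sum X_i\wedge Y_i\in R_{\C}$, we set $da(r)=\sum\big(X_ia(Y_i)-Y_ia(X_i)\big)$. This vanishes if $a$ is a horizontal differential $D\varphi$.

\begin{lem}\label{moments}
All distributions below have compact support.
\begin{itemize}
\item[(a)] If $Pu=0$, for a left invariant operator $P$ whose image in the symmetric algebra of $V_{\C}$ is not zero, then $u=0$.
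\item[(b)] If $da$ vanishes on a subspace $R'\subseteq R_{\C}$ of full rank, then $a=D\varphi$ for some $\varphi$.
\end{itemize}
\end{lem}
\begin{proof}
A distribution $u$ is determined by its moments $u_I(x)=\int z^Iu\,dz$. For $X\in V$, the moment $(Xu)_I$ equals $\partial_Xu_I$ plus terms involving moments of lower order. In (a), a nonzero moment of lowest order would solve a nontrivial equation with constant coefficients. This is impossible, by Fourier transform.

In (b), assume that the moments of $a$ of order less than $j$ vanish. For $|I|=j$ the form $\xi\wedge\hat a_I(\xi)$ annihilates $R'$, and hence is zero. So $a_I=d\varphi_I$, with $\varphi_I$ compactly supported in $V$. Choose $\varphi$ with these moments of order $j$ and with vanishing lower moments. Then the moments of $a-D\varphi$ vanish up to order $j$. By induction, $Pa=0$ for every left invariant operator $P$ with $PD=0$.

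Choose a linear section $T\mapsto\sum X_i\wedge Y_i$ of the bracket, and extend $a$ to a one-form on $G$ by $a(T)=\sum(X_ia(Y_i)-Y_ia(X_i))$. The components of its exterior derivative are of the form $Pa$ with $PD=0$. So it is closed, and has a primitive with compact support.
\end{proof}

\begin{lem}\label{absirr}
The space $V_{\C}$ is irreducible under $H$, and $H$ does not act on $V$ by similarities of a Euclidean metric.
\end{lem}
\begin{proof}
If $V_{\C}$ is reducible, $H$ commutes with a complex structure $\mathcal J$. Then the complex components of $w_1$ are annihilated by $X+i\mathcal JX$, for $X\in V$, and $w_1=0$ by Lemma~\ref{moments}. If $H$ acts by similarities, then $\|Df\|^Q=J_f$ for the normalised Hilbert--Schmidt norm, and integration of \eqref{convex} gives $Dw_1=0$. In both cases $f$ would be the identity.
\end{proof}

\subsection{Pullback of forms}
We give weight $1$ to $V$ and $V^*$, and weight $2$ to $W$ and $W^*$. A form has weight at least $j$ if all its left invariant components do. The Pansu pullback $f^*_P$ is defined by using $Df$ in place of the ordinary differential. Kleiner, M\"uller and Xie proved the following for maps of class $W^{1,p}_{\rm loc}$, $p>Q$ (see \cite[\S1 and Theorem 4.2]{KMX1}, where weights have the opposite sign). Here $\alpha$ is a smooth form and $\zeta$ a test form of the appropriate degree.
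\begin{itemize}
\item[(K4)] There are smooth maps $f_\rho\to f$ such that $\int f_\rho^*\alpha\wedge\zeta\to\int f_P^*\alpha\wedge\zeta$ whenever the weights of $\alpha$ and $\zeta$ add up to at least $Q$.
\item[(K5)] $\int f^*_P(d\alpha)\wedge\zeta=\pm\int f_P^*\alpha\wedge d\zeta$, if the weights add up to at least $Q$ on both sides.
\end{itemize}
The $f_\rho$ are local averages of $f$, defined by a centre of mass which commutes with left translations and dilations. Thus they converge smoothly to the identity on $\Fix^\circ f$.

Let $\alpha$ be a closed left invariant complex form, and $c\in\Lambda\mt_{\C}$ a Lie algebra cycle, both homogeneous of the same degree and weight. Then
\begin{equation}\label{mean}
\int_G\big(\alpha(Df\,c)-\alpha(c)\big)=0.
\end{equation}
Indeed, $i_c\vol$ is closed. Take $\zeta=\chi\,i_c\vol$, where $\chi=1$ near the support of $w$, and write $\alpha=d\alpha'$. By Stokes' formula $\int f^*_\rho\alpha\wedge\zeta$ only depends on $f_\rho$ near the support of $d\chi$. So it tends to $\int\alpha\wedge\zeta$, and (K4) gives \eqref{mean}.

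\begin{lem}\label{fullrank}
The space $R$ has full rank.
\end{lem}
\begin{proof}
Otherwise there is a real $0\neq\mu\in W^*$ with $\mu([X,Y])=(\xi\wedge\eta)(X,Y)$. Let $\theta_\mu$ be the corresponding left invariant one-form. We apply \eqref{mean} to $\alpha=\xi\wedge\eta\wedge\theta_\mu$ and $c=X\wedge Y\wedge[X,Y]$, and obtain
\[
\int_G\Big((\xi\wedge\eta)(Df\,X,Df\,Y)^2-(\xi\wedge\eta)(X,Y)^2\Big)=0.
\]
Taking $X\in\ker\xi\cap\ker\eta$ and $Y$ arbitrary, we see that $Df$ preserves $\ker\xi\cap\ker\eta$. Since $n\geq3$, this contradicts irreducibility.
\end{proof}

\begin{lem}\label{quadratic}
If $R'\subseteq R_{\C}$ is an $H$-submodule of full rank, then $H$ acts trivially on $R_{\C}/R'$.
\end{lem}
\begin{proof}
Let $\sigma\in\Lambda^2V^*_{\C}$ annihilate $R'$. The horizontal form
\begin{equation}\label{prim}
a(X)=\sigma(w_1,X)+\tfrac12\sigma(w_1,Xw_1)
\end{equation}
has compact support. By mollifying $w_1$ we find that $da(r)=\sigma(Df\,r)-\sigma(r)$ for $r\in R_{\C}$. This vanishes on $R'$, and hence, by Lemma~\ref{moments}, on $R_{\C}$.
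\end{proof}

For $R'\subseteq\Lambda^2V$, let $\Li(R')=\sum_{j\geq1}\Li_j(R')$ be the quotient of the free Lie algebra on $V$ by the ideal generated by $R'$. With $\hat W=\Lambda^2V/R'$, the dual of $\Li_3(R')$ is the kernel of the product $V^*\otimes\hat W^*\to\Lambda^3V^*$.

\begin{lem}\label{cubic}
If $R'\subseteq R$ is an $H$-submodule of full rank, then $H$ acts trivially on $\Li_3(R')$, and no nonzero decomposable complex two-form annihilates $R'$.
\end{lem}
\begin{proof}
Let $\hat G$ be the group of step two with Lie algebra $V\oplus\hat W$. We first lift $f$ to $\hat G$, when $R'\neq R$. By Lemma~\ref{quadratic}, $\hat W=W\oplus R/R'$, and the second component $\sigma$ of the bracket is $H$-invariant. By irreducibility $H$ preserves a symplectic form on $V$. Since $Df/|Df|$ stays in a compact subset of $G_0$, the map $f$ is Lipschitz. The form \eqref{prim} is bounded, and equals $D\varphi$ by Lemma~\ref{moments}. Then $(w_1,w_2,\varphi)$ solves \eqref{E} on $\hat G$, and so it is the displacement of a Lipschitz map $\hat f$, with the same horizontal derivative as $f$. When $R'=R$ we take $\hat f=f$.

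Let $\sum\xi_j\otimes\mu_j\in\Li_3(R')^*$. The two-form $\sum\xi_j(x)\mu_j$ on $V$ is closed, and has a primitive $\alpha''$. Thus $\alpha=\sum\xi_j\wedge\theta_{\mu_j}$ is the differential of $\alpha'=\sum\xi_j(x)\theta_{\mu_j}+\alpha''$. The horizontal part $a$ of $\hat f_P^*\alpha'-\alpha'$ only involves $f_1$ and $\alpha''$, and comes from a compactly supported form on $G$.

For test bivector fields on $\hat G$ set $\partial(\psi X\wedge Y)=(Y\psi)X-(X\psi)Y-\psi[X,Y]$. This is the transpose of $d$. If $b$ has values in $\Lambda^2V\oplus(V\wedge\hat W)$ and $\partial b$ is horizontal, then (K5), with $\zeta=i_b\vol$, gives
\begin{equation}\label{bivector}
\int(\hat f^*_P\alpha-\alpha)(b)=\int a(\partial b).
\end{equation}
For $b=\psi r$, with $r\in R'$, the left hand side is zero. Hence $da$ vanishes on $R'$, and $a$ is a horizontal differential by Lemma~\ref{moments}. Thus the right hand side of \eqref{bivector} is always zero. Now take $b=\psi X\wedge T-(X\psi)s$, where $s\in\Lambda^2V$ projects to $T\in\hat W$. Then $\partial b$ is horizontal, and we get $\hat f_P^*\alpha=\alpha$. This proves the first statement.

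If $\xi\wedge\eta\neq0$ annihilates $R'$, then $\xi\otimes(\xi\wedge\eta)$ belongs to $\Li_3(R')_{\C}^*$ and is fixed by $H$. So $\C\xi$ is invariant, contradicting Lemma~\ref{absirr}.
\end{proof}

\section{Non existence of maps with compact support}\label{s6}
\subsection{Irreducibility of the relations}
\begin{lem}\label{grass}
Let $R_1,R_2\subseteq\Lambda^2V_{\C}$. If no nonzero decomposable two-form annihilates $R_1+R_2$, then $R_1$ or $R_2$ has full rank.
\end{lem}
\begin{proof}
In the Grassmannian of two-planes of $V^*_{\C}$, let $\Sigma_\xi$ be the variety of planes containing $\xi\neq0$. Assume that neither $R_i$ has full rank. Then the variety of planes annihilating $R_i$ has an irreducible component $Y_i$ which meets all $\Sigma_\xi$.

By \cite{Kl}, the product of the classes of two subvarieties is effective, and it is nonzero exactly when all their translates meet. The class of $Y_1$ is a positive combination of classes of Schubert varieties. Hence one of these, say $\Omega=\{\Pi\subseteq F\mid\Pi\cap E\neq\{0\}\}$, meets all $\Sigma_\xi$. Then $F=V^*_{\C}$, and $\Omega$ contains $\Sigma_\xi$ for $\xi\in E$. So all translates of $\Omega$ meet $Y_2$. Therefore $[Y_1][Y_2]\neq0$ and $Y_1\cap Y_2\neq\emptyset$, against the assumption.
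\end{proof}

Write $R=R^H\oplus R_0$, where $R^H$ consists of the invariants. By Lemmas~\ref{fullrank} and~\ref{cubic}, Lemma~\ref{grass} applies to every decomposition of $R_{\C}$. Since $\dim R^H\leq1<n-1$ by Schur's lemma, $R_0$ has full rank. If $(R_0)_{\C}$ were a sum $R_1\oplus R_2$ of nonzero submodules, then $R_1\oplus R^H_{\C}$ or $R_2$ would have full rank, contradicting Lemma~\ref{quadratic}.

Until the end of the next subsection all spaces and groups are complexified. We set $\Li=\Li(R_0)$, and summarise what we know:
\begin{equation}\label{summary}
\parbox{.84\textwidth}{$V$ and $R_0$ are irreducible $H$-modules; $\dim\Li_2\geq2$; $\Li_3$ is a trivial module; no nonzero decomposable form annihilates $R_0$.}
\end{equation}
Moreover the identity component $H^0$ does not act by scalars, by Lemma~\ref{absirr}.

\subsection{Reduction to three algebras}
\begin{lem}
The group $H^0$ is irreducible on $V$.
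\end{lem}
\begin{proof}
The trivial module $\Li_3$ is a quotient of $V\otimes\Li_2$, so that $\dim\Li_3\leq(\dim\Li_2)/n\leq(n-1)/2$. On the other hand $\dim\Li_3\geq(n^3-n)/3-n\dim R_0$. Hence $\dim R_0>\frac12\dim\Lambda^2V$. If $\Lambda^2V=M_1\oplus M_2$ as an $H$-module, then $R_0$, being irreducible, lies in one summand. So one of $M_1^*,M_2^*$ contains no nonzero decomposable form.

Let $V_1,\dots,V_k$ be the isotypic components of $V$ for $H^0$. They are permuted transitively by $H$. If $k\geq2$ and $\dim V_i\geq2$, we get a contradiction from $M_1=\sum\Lambda^2V_i$ and $M_2=\sum_{i<j}V_i\wedge V_j$.

If all $V_i$ are lines, order their weights by a generic linear functional. The sum of the two largest has multiplicity one in $\Lambda^2V$. By \eqref{summary}, $R_0$ contains the corresponding $V_i\wedge V_j$. Then $R_0$ is a sum of lines of this form, and \eqref{summary} forces it to contain all of them. This gives $\Li_2=\{0\}$, which is excluded.

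Thus $k=1$, and $H$ preserves a decomposition $V=E\otimes F$, where $H^0$ is irreducible on $E$ and trivial on $F$, and $\dim E\geq2$. The summands $S^2E\otimes\Lambda^2F$ and $\Lambda^2E\otimes S^2F$ give a contradiction unless $\dim F=1$.
\end{proof}

Let $\st$ be the semisimple part of the Lie algebra of $H$.

\begin{prop}\label{three}
The triple $(\st,V,W)$ is one of
\[
(\mathfrak{sl}_7,\Lambda^3\C^7,\Lambda^6\C^7),\qquad(\mathfrak{so}_{14},\text{half-spin},\C^{14}),\qquad(\mathfrak{so}_7,\text{spin},\C^7).
\]
\end{prop}
\begin{proof}
Let $\alpha_i$ be the simple roots of $\st$ and $F_i$ the negative Chevalley generators. Let $v\in V$ be a vector of highest weight $\lambda$, and $I$ the set of $i$ with $\lambda_i=\langle\lambda,\alpha_i^\vee\rangle>0$. For $i\in I$, the highest weight vector $v\wedge F_iv$ spans the weight space $2\lambda-\alpha_i$ of $\Lambda^2V$. The dual weight vector is decomposable, so that $v\wedge F_iv\in R_0$. As $R_0$ is irreducible under $H$, these vectors generate it over $\st$, and the diagram automorphisms fixing $\lambda$ are transitive on $I$.

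Add a node $0$ to the diagram of $\st$, joined to the nodes $i\in I$ by $\langle\alpha_i,\alpha_0^\vee\rangle=-1$ and $\langle\alpha_0,\alpha_i^\vee\rangle=-\lambda_i$. The new diagram is connected. Let $\kt=\sum\kt_j$ be its Kac--Moody algebra \cite{Ka2}, graded by the coefficient of $\alpha_0$. Then $\kt_{-1}\simeq V$, with $F_0$ corresponding to $v$, and $\kt_{-1}$ generates $\kt_{<0}$. The relations $[F_0,[F_0,F_i]]=0$ show that $\kt_{<0}$ is a quotient of $\Li$.

We claim that $\Li_4=\{0\}$. Since $\Li_3$ is trivial, the kernel of the surjection $V\otimes\Li_3\to\Li_4$ is $V\otimes\mathfrak z$, for a subspace $\mathfrak z$. The independent vectors $v$ and $v'=F_iv$ commute in $\Li$. So $v\otimes[v',T]-v'\otimes[v,T]$ is in the kernel for all $T\in\Li_2$. Hence $[v,\Li_2]\subseteq\mathfrak z$, and $\mathfrak z=\Li_3$ by equivariance.

Therefore $\kt$ is a finite dimensional simple Lie algebra. Moreover $\Li=\kt_{<0}$, by Serre's theorem: the semidirect sum of $\Li$ with the algebra generated by the $F_i$ is generated by $v$ and the $F_i$, and they satisfy Serre's relations.

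The root $\alpha_0$ is not shorter than its neighbours, and these are permuted transitively by the diagram automorphisms fixing it. So $0$ is an end node, the middle node of $A_{2l-1}$, or the central node of $D_4$. By inspection, $\dim\kt_{-2}\leq1$ except, in Bourbaki's numbering, for
\[
(E_7,\alpha_2),\qquad(E_8,\alpha_1),\qquad(F_4,\alpha_4),\qquad(E_8,\alpha_2).
\]
In the last case $\kt_{-3}$ is a nontrivial module of dimension $8$, which is excluded. In the other three $\Li_2$ is irreducible, hence equal to its quotient $W$, and we obtain the stated triples.
\end{proof}

\subsection{The exceptional cases}
In the three cases no outer automorphism of $\st$ fixes $\lambda$. Thus $H\subset\C^*\cdot\mathbf S$, where $\mathbf S$ is the connected complex group of $\st$.

\begin{prop}\label{nocompact}
There is no map $f$ as in Proposition~\ref{compact}.
\end{prop}
\begin{proof}
\emph{The cases of $E_7$ and $E_8$.} There is an abelian subspace $V'\subset V_{\C}$ of dimension $2k$, which is the top eigenspace of a dominant coweight, and on which the corresponding Levi subalgebra acts through the vector representation of $\mathfrak{so}_{2k}$ and scalars. In the first case $k=3$ and $V'=e_1\wedge\Lambda^2\langle e_2,\dots,e_5\rangle$. In the second, $k=4$ and $V'$ is spanned by the weights whose first three coordinates are $\frac12$.

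The eigenspaces $\Lambda_\pm$ of the Hodge operator on $\Lambda^kV'$ have different highest weights. So they generate distinct irreducible $\mathbf S$-submodules $E_\pm$ of $\Lambda^kV_{\C}$. Let $\alpha\in\Lambda^kV_{\C}^*$ annihilate $E_-$, and let $\sigma$ be the restriction of $(Df)^*\alpha-\alpha$ to $V'$. It has compact support and vanishes on $\Lambda_-$. The fields of $V'$ commute. Hence, as one sees by mollifying $f_1$, the form $\sigma$ is closed for the exterior derivative along $V'$. Being an eigenvector of the Hodge operator it is also coclosed, and so $\sum X_i^2\sigma=0$ for an orthonormal basis $X_i$ of $V'$. By Lemma~\ref{moments}, $\sigma=0$. Since $\alpha$ is arbitrary on $E_+$, the group $H$ fixes all elements of $\Lambda_+$. This is absurd.

\emph{The case of $F_4$.} There is a real quadratic form $q$ on $V$ which each $A\in\C^*\cdot\mathbf S$ multiplies by a factor $m(A)$, real for $A\in H$. It is not definite, by Lemma~\ref{absirr}. Hence the real form of $\mathfrak{so}_7$ is $\mathfrak{so}(3,4)$, and $q$ has signature $(4,4)$.

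The weights of $\C^*\cdot\mathbf S$ are $\frac12(1;\pm1,\pm1,\pm1)$ on $V_{\C}$, and $(1;0)$, $(1;\pm e_i)$ on $W_{\C}$. The character $m$ is $(1;0)$. Write $\mt_{\C}=\pt\oplus\pt'$, where the sum of the last three coordinates of the weights is nonnegative on $\pt$ and negative on $\pt'$. Both summands are nilpotent subalgebras. Hence a generator $c$ of $\Lambda^8\pt$ is a cycle, and the volume form $\alpha$ of $\mt_{\C}/\pt'$ with $\alpha(c)=1$ is closed. The weight of $c$ is
\[
(6;2,2,2)=4\cdot\tfrac12(1;1,1,1)+4\cdot(1;0).
\]
Let $v_\pm$ be highest and lowest weight vectors of $V_{\C}$, with $q(v_+,v_-)=1$. Then
\[
\alpha(Ac)=m(A)^4\,q(Av_+,v_-)^4,\qquad A\in\C^*\cdot\mathbf S.
\]
Indeed, both sides agree on the maximal torus, and are invariant under the two opposite maximal unipotent subgroups acting on the left and on the right, respectively.

We apply \eqref{mean} to arbitrary $\mathbf S$-translates of $\alpha$ and $c$. As $\mathbf S$ is transitive on nonzero null vectors,
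\[
\int_G\Big(m(Df)^4\,q(Df\,v,v')^4-q(v,v')^4\Big)=0
\]
for all null $v,v'$. If they are real and orthogonal, this gives $q(Df\,v,v')=0$ almost everywhere. The real null vectors orthogonal to $v$ span $v^\perp$. So $Df$ preserves the line $\R v$, contradicting irreducibility.
\end{proof}

\section{The regularity theorem}\label{s7}
\begin{thm}\label{main}
Let $G$ be a Carnot group of step two whose Lie algebra has a finite dimensional Tanaka prolongation or, equivalently, satisfies \eqref{rank}. Then every quasiconformal homeomorphism between open subsets of $G$ is a real analytic contact diffeomorphism, and every quasisymmetric homeomorphism of $G$ is affine.
\end{thm}
\begin{proof}
We argue by induction on $\dim G$, so that \eqref{ind} holds. If some quasiconformal map had a point which is not regular, Proposition~\ref{compact} would contradict Proposition~\ref{nocompact}. This proves the first statement. The second follows from it, since Cowling and Ottazzi \cite{CO} proved that the smooth global quasiconformal maps of a rigid Carnot group are affine.
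\end{proof}

\begin{cor}[Xie's conjecture in step two]
Let $G$ be a Carnot group of step two which is not a real Heisenberg group. Then every quasiconformal homeomorphism between open subsets of $G$ is locally bi-Lipschitz, and every quasisymmetric homeomorphism of $G$ is bi-Lipschitz.
\end{cor}
\begin{proof}
For rigid groups this follows from Theorem~\ref{main}. For the others it was proved in \cite{KMX2}.
\end{proof}

\begin{exam}
Let $\st$ be a real semisimple Lie algebra, and take $V=W=\st$, with the bracket $V\times V\to W$ of $\st$. The nonzero adjoint orbits of $\st_{\C}$ have positive even dimension, so that \eqref{rank} holds and Theorem~\ref{main} applies. Here $G_0$ contains the automorphisms of $\st$. When $\st$ is not compact it preserves no conformal Euclidean structure on $V$, and the theory of $1$-quasiconformal maps cannot be used.
\end{exam}

\end{document}
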